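\documentclass[11pt]{article}
\usepackage{indentfirst,times,fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bool}{\{0,1\}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\nK}{\mathsf{nK}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\Hint}{\mathsf{Hint}}
\newcommand{\adv}{\mathsf{adv}}
\DeclareMathOperator*{\Exp}{\mathbf{E}}
\DeclareMathOperator*{\Prob}{\mathbf{Pr}}

\title{Near-Optimal Language Compression Without Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given access to a set $A\subseteq\bool^n$, each of its elements can be described with about $\log|A|$ bits. The language compression problem asks how many more bits are needed if descriptions must be decoded in polynomial time. Buhrman, Lee and van Melkebeek \cite{BLvM05} obtained an excess of $O(\log^3 n)$ bits for decoders that use both nondeterminism and randomness. With nondeterminism alone their excess is about $\sqrt{\log|A|}\cdot\log n$, and it has remained open whether the square root is necessary.

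We show that it is not. Every element of every set $A$ has a description of length $\log|A|+O(\log^2 n)$ that can be decoded in nondeterministic polynomial time. The proof starts from the derandomized reconstruction of Goldberg, Hu, Lu, Lyu and Oliveira \cite{GHLLO26}, and draws the required randomness from the very string that is being compressed. The same method lowers the additive error in Hirahara's worst-case to average-case reduction for time-bounded Kolmogorov complexity \cite{Hir18} from $\widetilde O(\sqrt n)$ to $O(\log^2 n)$, and gives a search-to-decision reduction with this error. No derandomization hypothesis is used.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

\subsubsection{Context and Motivation}

Many arguments in Kolmogorov complexity begin with the observation that a member of a small set is easy to describe. If $A$ is decidable and $x\in A^{=n}=A\cap\bool^n$, then
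\[
  \K(x)\le\log|A^{=n}|+O(\log n),
\]
because $x$ is determined by its rank in $A^{=n}$. This is the \emph{language compression} theorem, and a counting argument shows that its leading term is optimal. Recovering $x$ from its rank, however, takes exponential time.

Sipser \cite{Sip83} initiated the study of language compression in polynomial time. He obtained the optimal length for programs that \emph{recognize} $x$, provided that they receive a long auxiliary random string. Without that string, Buhrman, Fortnow and Laplante \cite{BFL01} achieved length $2\log|A^{=n}|+O(\log n)$, and the factor $2$ is necessary for deterministic programs \cite{BLM00}. It remains necessary for randomized programs \cite{BLvM05}.

Nondeterminism removes the factor $2$. Buhrman, Lee and van Melkebeek \cite{BLvM05} proved that every $x\in A^{=n}$ has a nondeterministic polynomial-time description of length
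\begin{equation}\label{eq:old}
  \log|A^{=n}|+O\Big(\big(\sqrt{\log|A^{=n}|}+\log n\big)\cdot\log n\Big),
\end{equation}
and that the excess drops to $O(\log^3 n)$ for Arthur--Merlin decoders. A small excess is also known in several other relaxed settings. One can give up on a small fraction of $A^{=n}$ \cite{BFL01}, or restrict $A$ and assume a circuit lower bound \cite{VZ15}, or let the description depend on public randomness \cite{HLO26}. The last of these variants underlies a recent hardness result for computing nondeterministic Kolmogorov complexity \cite{HLO26}. For the original setting, \eqref{eq:old} has to our knowledge been the best bound for two decades. This leaves the following question.

\begin{center}
\emph{Does nondeterminism alone suffice for language compression with polylogarithmic excess?}
\end{center}

The same square root appears in meta-complexity. Hirahara \cite{Hir18} showed that an errorless heuristic for time-bounded Kolmogorov complexity $\K^t$ gives a worst-case algorithm that finds, for a string of complexity $s$, a program of length $s+\widetilde O(\sqrt s)$. In both results the loss is incurred when the random choices of a reconstruction procedure are written into the description.

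\subsubsection{Summary of Contributions}

\begin{enumerate}
\item We answer the question affirmatively, with excess $O(\log^2 n)$. This is smaller than the excess obtained in \cite{BLvM05} even for Arthur--Merlin decoders.
\item We reduce the additive error in Hirahara's reduction to $O(\log^2 n)$. In particular, if $\K^t$ can be estimated within $O(\log^2 n)$ in polynomial time, then programs of that quality can also be found.
\item Both results follow from one statement about an arbitrary string $x$ and an arbitrary dense set $S$. Some $y\in S$ is either simple given $x$, or makes $x$ simple given access to $S$, where ``simple'' refers to deterministic polynomial time.
\end{enumerate}

We do not reach the excess $O(\log n)$ of the time-unbounded theorem, and we leave open whether it can be attained.

\subsection{Results}

\paragraph{Notions from Time-Bounded Kolmogorov Complexity.}
The complexity $\K^t(x)$ is the length of a shortest program that prints $x$ within $t$ steps. For an oracle $A$, the complexity $\nK^{t,A}(x)$ is the length of a shortest nondeterministic $A$-oracle program that runs in time $t$, prints $x$ on some computation path, and prints $x$ or $\bot$ on every path. Such a program can be turned into one that accepts $x$ and no other string. Our upper bounds therefore apply to the distinguishing measure $\mathsf{CND}$ of \cite{BFL01,BLvM05} as well.

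\subsubsection{Language Compression}

\begin{theorem}[Near-Optimal Nondeterministic Language Compression]\label{t:lc}
There are a polynomial $p$ and a constant $c$ such that, for every language $A$, every $n\ge2$ and every $x\in A^{=n}$,
\[
  \nK^{p(n),A}(x)\le\log|A^{=n}|+c\log^2 n .
\]
If $A\in\NP$, the bound holds without the oracle, with $p$ and $c$ depending on $A$.
\end{theorem}

\subsubsection{Finding Short Programs}

A \emph{natural property against $\K^t$} is a deterministic polynomial-time algorithm $P(y,1^t)$ such that, for some constant $a$, all large $m$ and all $t\ge m$,
\begin{itemize}
\item $P(\cdot,1^t)$ accepts at least a $1/m$ fraction of $\bool^m$, and
\item $P(\cdot,1^t)$ rejects every $y\in\bool^m$ with $\K^t(y)\le m-a\log^2m$.
\end{itemize}
An errorless heuristic for the question ``is $\K^t(y)\le m-2$?'' gives such a property if it gives up on at most a quarter of the strings $y\in\bool^m$.

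\begin{theorem}[Worst-Case Compression from Average-Case Easiness]\label{t:search}
Item 1 implies Item 2, and Item 2 implies Item 3. Throughout, $n=|x|$ and $t\ge n$.
\begin{enumerate}
\item \emph{(Decision).} For some polynomial $p$ and constant $c$, a deterministic polynomial-time algorithm on input $(x,1^t,1^s)$ distinguishes $\K^t(x)\le s$ from $\K^{p(t)}(x)>s+c\log^2n$.
\item \emph{(Natural property).} There is a natural property against $\K^t$.
\item \emph{(Search).} A zero-error randomized algorithm, running in expected polynomial time on input $(x,1^t)$, outputs a deterministic program of length at most $\K^t(x)+O(\log^2n)$ that prints $x$ in time $\poly(t)$.
\end{enumerate}
\end{theorem}

Errors below the $\widetilde O(\sqrt{\K^t(x)})$ of \cite{Hir18} were previously obtained for randomized variants of $\K^t$, or under hypotheses that supply a pseudorandom generator, such as $\mathsf{DistNP}\subseteq\mathsf{AvgP}$ or circuit lower bounds for $\mathsf E$ (see \cite{Hir20,HKLO24}). Mazor and Pass \cite{MP24} gave an unconditional worst-case search-to-decision reduction with the smaller error $O(\log n)$, but it runs in time $2^{\varepsilon n}$. As in \cite{Hir18}, our reduction is non-black-box, since the program it outputs contains the code of the assumed algorithm.

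\subsubsection{A Comparability Theorem}

\begin{theorem}[Every Dense Set Contains a String Comparable to $x$]\label{t:main}
There are a constant $c$, a deterministic polynomial-time algorithm $\Gen$, and a deterministic polynomial-time oracle algorithm $\Dec$ with the following property. Let $N\ge2$ and $1\le n,m\le N$. Let $x\in\bool^n$, and let $S\subseteq\bool^m$ have density at least $1/N$. Then there are $y\in S$ and a string $\alpha$ of length at most $c\log^2N$ such that
\[
  \text{\emph{(i)}}\quad \Gen(1^N,x,\alpha)=y
  \qquad\text{or}\qquad
  \text{\emph{(ii)}}\quad \Dec^S(1^N,y,\alpha)=x .
\]
The algorithm $\Dec$ makes at most four rounds of parallel queries. Moreover, given $(1^N,m,x)$ and oracle access to $S$, a zero-error randomized algorithm finds such a pair $(y,\alpha)$ in expected time $\poly(N)$.
\end{theorem}

Note that $\Gen$ does not query $S$. Thus $\Gen(1^N,x,\cdot)$ is a hitting set generator with seed length $O(\log^2N)$. Its reconstruction is deterministic, and the advice $(y,\alpha)$ exceeds the output length by only $O(\log^2N)$ bits.

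\section{Techniques}

\paragraph{The source of the square root.}
The proof of \eqref{eq:old} hashes $x$ to $m\approx\log|A^{=n}|$ bits with Trevisan's generator \cite{Tre01}, and recovers $x$ by a hybrid argument. The description consists of the seed, a prefix of the hash value, random bits that replace the rest of it, and tables that record how the prefix changes with the seed. A short seed leads to large tables. A long seed makes the tables small, but it must itself be stored. Balancing the two costs gives the square root.

\paragraph{Derandomizing reconstruction with a second generator.}
Goldberg, Hu, Lu, Lyu and Oliveira \cite[Section~12.3]{GHLLO26} meet a related obstacle in their lower bound for computing nondeterministic Levin complexity. They produce the random bits of one reconstruction by running the generator a second time, on an incompressible string. If the resulting bits fail, a second reconstruction compresses that string. In their setting the string is guessed, and it is certified by the algorithm whose existence they are refuting.

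We have no such algorithm, so we take the second string from $x$ itself. We fill an initially random $m$-bit string with many short hashes of a prefix of $x$. Each hash has its own seed, which lies in the part that is still random. We then overwrite these seeds with hashes of a longer prefix of $x$, which needs far fewer seeds, and we repeat. If the process finishes, the resulting string is determined by $x$ and $O(\log N)$ integers. If instead the probability of lying in $S$ drops at some step, the hybrid argument recovers the current prefix of $x$. The long seed costs nothing in either case, because it is part of the $m$ bits and carries information about $x$.

Using one part of a source to seed the extraction from another is the block-source method of Nisan and Zuckerman \cite{NZ96}, and trying all the places at which to cut the source is standard in disperser constructions \cite{TS02}. Storing data in the random choices of an encoder is known as bits-back coding \cite{HvC93}. Our choice of the first prefix at which the behavior changes also resembles an argument in \cite[Section~10.1]{GHLLO26}, which builds on \cite{HMO26} and on a suggestion of Hanlin Ren.

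\paragraph{Keeping the decoder efficient (Theorem \ref{t:main}).}
The main difficulty is that overwriting the seeds can destroy our ability to decode the first prefix. One could add the condition ``the first prefix can be decoded'' to the test $S$. But this condition has only inverse polynomial density, and checking it takes polynomially many queries. Adding such a condition in each of $\log N$ stages would make the running time superpolynomial.

We therefore enlarge the set of strings satisfying the condition by shifts from a small-bias set, until it contains almost every string. The condition can then be imposed for one stage and \emph{dropped} afterwards, at negligible cost in density. In the next stage we hash the whole current prefix into positions on which nothing else depends. A drop in probability there recovers that prefix directly, without reference to earlier conditions. If the drop comes late, the number of unfilled positions has halved and we continue. If one more bit of $x$ turns an early drop into no drop at all, there is so much spare room that a wasteful encoding finishes the proof. In the end the decoder runs at most four reconstructions, whatever the number of stages.

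\paragraph{The applications (Theorems \ref{t:lc} and \ref{t:search}).}
In each case we choose a dense set $S$ that rules out alternative (i). For Theorem~\ref{t:lc} the complement of $S$ is in $\NP^A$. We remove the oracle $S$ by storing the number of queries that fall in the complement, a standard device that is also used in \cite{BLvM05,HLO26,GHLLO26}.

\section{Preliminaries}

\subsection{Notation and Computational Model}

We write $x_{\le j}$ for the first $j$ bits of $x$. Sets are identified with their indicator functions, and $\mu(f)$ denotes the mean of $f$ under the uniform distribution. We fix a universal machine with polynomial simulation overhead. A fixed algorithm together with inputs $\alpha$ and $y$ is a program of length $|y|+O(|\alpha|+\log|y|)$.

Until the end of Section~\ref{s:main}, the parameter $N$ is sufficiently large and is known to all algorithms. (For bounded $N$, Theorem~\ref{t:main} holds with $\alpha$ containing $y$.) \emph{Efficient} means running in time $\poly(N)$, and \emph{short} means of length $O(\log^2N)$. The implied constants are absolute. A \emph{round} is a batch of parallel oracle queries.

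\subsection{Pseudorandomness}

We use three known constructions.
\begin{itemize}
\item \emph{List-decodable codes} \cite{STV01}. For all $k$ and $\gamma>0$ there is a binary code with $k$-bit messages and block length $2^\ell\le\poly(k/\gamma)$. In deterministic time $\poly(k/\gamma)$ one can encode, and one can list all messages whose codewords agree with a given word on at least a $1/2+\gamma$ fraction of the positions.
\item \emph{Weak designs} \cite{RRV02}. For all $\ell$ and $b$, and $d=\lceil\ell/\ln2\rceil\cdot\ell$, one can construct in time $\poly(b,d)$ sets $I_1,\dots,I_b\subseteq[d]$ of size $\ell$ with $\sum_{j<k}2^{|I_j\cap I_k|}\le2(b-1)$ for every $k$.
\item \emph{Small-bias sets} \cite{NN93}. For all $L$ and $\lambda>0$ one can construct in time $\poly(L/\lambda)$ a multiset $\mathcal A\subseteq\bool^L$ on which every nontrivial character has mean at most $\lambda$ in absolute value.
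\end{itemize}

The next lemma is the usual analysis of Trevisan's generator \cite{Tre01,RRV02}. We include the proof because we need the advice to be sampled without looking at the distinguisher.

\begin{lemma}[Reconstruction]\label{l:rec}
There is $d=\Theta(\log^2N)$ such that, uniformly in $1\le b\le N$, there are
\begin{itemize}
\item an efficient map $E_b\colon\bool^{\le N}\times\bool^d\to\bool^b$,
\item an efficient randomized algorithm $\Hint_b(w)$ that outputs a string $\kappa$ of at most $3b+2d$ bits, and
\item an efficient deterministic algorithm $\Rec^D(\kappa)$ that makes one round of queries and outputs a list,
\end{itemize}
with the following property. For $D\colon\bool^d\times\bool^b\to\bool$, let
\[
  \adv_w(D)=\Exp_{\sigma,v}[D(\sigma,v)]-\Exp_\sigma[D(\sigma,E_b(w,\sigma))].
\]
If $\adv_w(D)\ge\varepsilon\ge N^{-13}$, then $\Prob_{\kappa\sim\Hint_b(w)}[w\in\Rec^D(\kappa)]\ge\varepsilon/N$.
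\end{lemma}

\begin{proof}
Pad $w$ to the $(N+1)$-bit string $w10\cdots0$, and let $\widehat w\colon\bool^\ell\to\bool$ be its codeword for $\gamma=N^{-14}/2$. Here $\ell=\Theta(\log N)$. Take a weak design, and let the $k$-th bit of $E_b(w,\sigma)$ be $e_k(\sigma)=\widehat w(\sigma|_{I_k})$.

The algorithm $\Hint_b$ chooses uniformly an index $k\in[b]$, the bits of $\sigma$ outside $I_k$, and bits $v_k,\dots,v_b$. It outputs $b$, these choices, and for each $j<k$ the table of $e_j$ as a function of $\sigma|_{I_j\cap I_k}$. This takes at most $3b+d+O(\log N)\le3b+2d$ bits. For every value of $\sigma|_{I_k}$, the algorithm $\Rec$ computes the prediction
\[
  v_k\oplus D\big(\sigma,\ e_1(\sigma)\cdots e_{k-1}(\sigma)\,v_k\cdots v_b\big).
\]
It list-decodes the resulting word and removes the padding.

Let $q_k=\Exp[D(\sigma,e_1(\sigma)\cdots e_k(\sigma)v_{k+1}\cdots v_b)]$. For fixed $k$, the prediction equals $e_k(\sigma)$ with probability
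\[
  \tfrac12(1-q_k)+\tfrac12(2q_{k-1}-q_k)=\tfrac12+q_{k-1}-q_k .
\]
Since $q_0-q_b\ge\varepsilon$, the expected agreement with $\widehat w$ is at least $1/2+\varepsilon/b$. The agreement is therefore at least $1/2+\varepsilon/(2b)\ge1/2+\gamma$ with probability at least $\varepsilon/b$.
\end{proof}

The list has length $\poly(N)$, so a position in it can be specified with $O(\log N)$ bits.

\begin{lemma}[Averaging over Contexts]\label{l:avg}
Let $(D_\xi)$ be a finite family of functions with $\Exp_\xi[\adv_w(D_\xi)]\ge2\varepsilon$, where $\varepsilon\ge N^{-13}$. Then, for uniform $\xi,\sigma,v$ and an independent $\kappa\sim\Hint_b(w)$,
\[
  \Prob\big[D_\xi(\sigma,v)=1\text{ and }w\in\Rec^{D_\xi}(\kappa)\big]\ge\varepsilon^3/N .
\]
\end{lemma}

\begin{proof}
We have $\adv_w(D_\xi)\ge\varepsilon$ with probability at least $\varepsilon$. For each such $\xi$ the two events are independent. Their probabilities are at least $\varepsilon$ and $\varepsilon/N$, respectively.
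\end{proof}

\begin{lemma}[Covering by Shifts]\label{l:shift}
Let $\mathcal A\subseteq\bool^L$ have bias at most $\lambda$, and let $Q\subseteq\bool^L$ be nonempty. For all but a $\lambda^2/\mu(Q)$ fraction of the strings $z$, there is $a\in\mathcal A$ with $z\oplus a\in Q$.
\end{lemma}

\begin{proof}
The function $g(z)=\Exp_{a\in\mathcal A}[Q(z\oplus a)]$ has mean $\mu(Q)$. By Parseval's identity its variance is at most $\lambda^2\mu(Q)$. Chebyshev's inequality now bounds $\Prob[g(z)=0]$.
\end{proof}

\section{Useful Results About Filling a Dense Set}

We work over the alphabet $\Sigma=\bool^d$, and we put
\[
  E=E_{100d},\qquad\eta=N^{-3},\qquad\theta=N^{-11}.
\]
Thus $E(w,\cdot)$ maps one symbol to $100$ symbols. Every string over $\Sigma$ below has at most $N$ bits.

\subsection{Passes and Stalls}

A \emph{schedule} on $[r]$ is a sequence $(\tau_1,B_1),\dots,(\tau_h,B_h)$ of \emph{seed positions} $\tau_i\in[r]$ and \emph{blocks} $B_i\subseteq[r]$ of size $100$, such that all the sets $\{\tau_i\}$ and $B_i$ are pairwise disjoint. In all our schedules the seed positions are consecutive and the blocks are consecutive intervals. A schedule is therefore specified by $O(\log N)$ bits.

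For a string $w$ and $0\le i\le h$, define the \emph{filling map}
\[
  \iota^w_i\colon\Sigma^{r-100i}\to\Sigma^r
\]
as follows. It writes the symbols of its argument, in order, on the positions outside $B_1\cup\dots\cup B_i$. For each $a\le i$, it then writes $E(w,\sigma_a)$ on $B_a$, where $\sigma_a$ is the symbol in position $\tau_a$.

A \emph{pass} consists of a test $f\colon\Sigma^r\to\bool$, a schedule, and a string $w$. Put $p_i=\mu(f\circ\iota_i^w)$. An \emph{outcome} of the pass is an index $i\in\{0,\dots,h\}$ such that
\begin{itemize}
\item $p_a-p_{a+1}\le4\eta$ for all $a<i$, and
\item either $i=h$, or $p_i-p_{i+1}\ge2\eta$.
\end{itemize}
An outcome always exists: take the first $i$ with $p_i-p_{i+1}\ge3\eta$, or $h$ if there is none. The slack in the definition will let us find one by sampling. We fix one outcome $i$ for each pass. We say that the pass \emph{completes} if $i=h$, and that it \emph{stalls at $i$} otherwise. In both cases,
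\begin{equation}\label{eq:loss}
  \mu(f\circ\iota_i^w)\ge\mu(f)-4N^{-2}.
\end{equation}

For $z\in\Sigma^r$ and $i<h$, let $f_{z,i}(\sigma,v)$ be the value of $f$ on the string obtained from $z$ by writing $\sigma$ in position $\tau_{i+1}$ and $v$ on $B_{i+1}$.

\begin{lemma}[A Stall Reveals the String]\label{l:stall}
Suppose that the pass stalls at $i$. For a hint $\kappa$, let
\[
  Q_\kappa=\big\{u\in\Sigma^{r-100i}\ :\ f(z)=1\text{ and }w\in\Rec^{f_{z,i}}(\kappa),\text{ where }z=\iota_i^w(u)\big\}.
\]
Then $\Exp[\mu(Q_\kappa)]\ge N^{-10}$ for $\kappa\sim\Hint_{100d}(w)$.
\end{lemma}

\begin{proof}
Split $u$ into the symbol $\sigma$ destined for $\tau_{i+1}$, the symbols $v$ destined for $B_{i+1}$, and the rest $\xi$. The contents of $B_1,\dots,B_i$ depend only on $\xi$. Hence $D_\xi=f_{z,i}$ depends only on $\xi$, and $f(z)=D_\xi(\sigma,v)$. Also $\Exp_\xi[\adv_w(D_\xi)]=p_i-p_{i+1}\ge2\eta$. Apply Lemma~\ref{l:avg}.
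\end{proof}

For each pass that stalls, we fix a hint $\kappa$ with $\mu(Q_\kappa)\ge\theta$, and we call $Q_\kappa$ the \emph{stall set}. This hint is short.

\subsection{Storing a String in a Dense Set}

If we can afford to waste the seed positions, then any string can be stored inside a dense set.

\begin{lemma}[Storage with Spare Room]\label{l:store}
Let $Q\subseteq\Sigma^\rho$ have density at least $\theta$, and let $W\in\Sigma^{100h}$ with $101h\le\rho$. Then there are $u\in Q$ and a short string $\beta$ such that $W$ is efficiently computable from $(u,\beta)$ with one round of queries to $Q$. Given $W$ and access to $Q$, an efficient randomized algorithm finds such a pair with probability at least $1/\poly(N)$.
\end{lemma}

\begin{proof}
Write $W=W_1\cdots W_h$ with $W_a\in\Sigma^{100}$, and take a schedule of length $h$ on $[\rho]$. Define $\iota_i$ like a filling map, except that $B_a$ receives
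\[
  W_a\oplus E(W_{a+1}\cdots W_h,\ \sigma_a).
\]
Given a string in the image of $\iota_i$ and the suffix $W_{i+1}\cdots W_h$, one can compute $W_i,W_{i-1},\dots,W_1$ in this order. Let $p_i=\mu(Q\circ\iota_i)$, so that $p_0\ge\theta$.

If $p_h\ge\theta/2$, take any $u\in Q$ in the image of $\iota_h$. Then $W$ is computed from $u$ and $h$ without queries.

Otherwise $p_i-p_{i+1}\ge\theta/(2N)\ge2N^{-13}$ for some $i<h$. Put $w=W_{i+2}\cdots W_h$. For $u$ in the image of $\iota_i$, consider the function
\[
  D(\sigma,v)=Q_{u,i}(\sigma,\ v\oplus W_{i+1}).
\]
As in Lemma~\ref{l:stall}, it depends only on the context $\xi$, and the average of $\adv_w(D)$ is $p_i-p_{i+1}$. By Lemma~\ref{l:avg}, a random $u$ in the image of $\iota_i$ and a random hint $\kappa$ satisfy $u\in Q$ and $w\in\Rec^D(\kappa)$ with probability at least $N^{-40}$. Let $\beta$ consist of $h$, $i$, $W_{i+1}$, $\kappa$, and the position of $w$ in the list. The decoder obtains $w$ with one round of queries, and then it obtains $W$.

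To find the pair, guess the case and the index $i$, and sample $u$ and $\kappa$.
\end{proof}

\subsection{Frames and Anchors}

From now on, $x$ and $S$ are as in Theorem~\ref{t:main}. Let $r_0=\lfloor m/d\rfloor$. By averaging, we can fix a string $\omega$ of $m-r_0d<d$ bits such that the map $\Phi_0(u)=u\omega$ on $\Sigma^{r_0}$ satisfies $\mu(S\circ\Phi_0)\ge1/(2N)$.

\begin{definition}[Frame]
A \emph{frame over $x_{\le j}$} is a map $\Phi\colon\Sigma^r\to\bool^m$ of the form $\Phi_0\circ\iota^{(1)}\circ\dots\circ\iota^{(a)}$, where $a\le2\log N+2$ and each factor $\iota^{(\cdot)}$ is a filling map for some prefix of $x_{\le j}$. Its \emph{plan} lists $m$, $\omega$, and for each factor the schedule, the number of filled blocks, and the length of the prefix.

Each symbol of the argument of $\Phi$ is copied through all the factors. Its position is \emph{busy} if some factor uses it as the seed of a filled block, and \emph{free} otherwise.
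\end{definition}

Plans are short. The following properties are immediate from the definition.
\begin{enumerate}[label=(F\arabic*)]
\item $\Phi$ is efficiently computable from the plan and $x_{\le j}$.
\item Every symbol of $u$ appears in $\Phi(u)$, at a location that is determined by the plan alone.
\item Overwriting a free position of $u$ changes $\Phi(u)$ only at the corresponding location.
\end{enumerate}

An anchor records that a prefix of $x$ can be decoded from an element of $S$ while many symbols remain available for storing other data.

\begin{definition}[Anchor]
A set $Q\subseteq\Sigma^\rho$ is an \emph{anchor of width $\rho$ for $x_{\le j}$} if the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item $\mu(Q)\ge\theta$.
\item Given $x_{\le j}$ and a fixed short string, membership in $Q$ is efficiently decidable with one round of queries to $S$.
\item For every $u\in Q$ there are $y\in S$ and a short string from which the pair $(x_{\le j},u)$ is efficiently computable with at most two rounds of queries to $S$.
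\end{enumerate}
\end{definition}

The set $\Phi_0^{-1}(S)$ is an anchor of width $r_0$ for the empty prefix. An anchor for $x_{\le j-1}$ is also an anchor for $x_{\le j}$, since the bit $x_j$ can be appended to the short string. Every anchor that we use is $\Phi_0^{-1}(S)$ or comes from one of the next two lemmas, with at most one appended bit. The constants implicit in the definition are therefore the same for all of them.

\begin{lemma}[A Stall on Free Positions]\label{l:free}
Let $\Phi$ be a frame over $x_{\le k}$ with domain $\Sigma^r$. Consider a pass with test $f=S\circ\Phi$ and string $x_{\le k}$, whose schedule uses only free positions. Suppose that it stalls at $i$, and let $\Phi_1=\Phi\circ\iota_i^{x_{\le k}}$. Then its stall set $Q_1$ is an anchor of width $r-100i$ for $x_{\le k}$. In \emph{(A3)} one can take $y=\Phi_1(u)$, and one round suffices.
\end{lemma}

\begin{proof}
Property (A1) holds by the choice of $\kappa$. For (A2), use the plan, the schedule, $i$ and $\kappa$. With $x_{\le k}$ we can compute $z=\iota_i^{x_{\le k}}(u)$, and by (F1) each value of $f$ costs one query to $S$. We evaluate $f(z)$ and answer the queries of $\Rec$ in a single round.

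For (A3), let $u\in Q_1$ and $y=\Phi_1(u)=\Phi(z)$. Then $y\in S$, and $u$ can be read from $y$ by (F2). The position $\tau_{i+1}$ and the positions in $B_{i+1}$ are free. By (F3), $f_{z,i}(\sigma,v)$ is the value of $S$ on $y$ with the corresponding locations overwritten by $\sigma$ and $v$. So we can run $\Rec^{f_{z,i}}(\kappa)$ from $y$ \emph{without knowing any part of $x$}. The short string also gives the position of $x_{\le k}$ in the list.
\end{proof}

The next lemma deals with busy positions. It is the step at which the randomness of one reconstruction is supplied by a second use of the generator.

\begin{lemma}[Two Reconstructions from One String]\label{l:two}
In the setting of Lemma~\ref{l:free}, let $r_1=r-100i$, and let $\mathcal A\subseteq\Sigma^{r_1}$ be the explicit multiset of bias $N^{-7}$. Define a test $g$ on $\Sigma^{r_1}$ by
\[
  g(z)=1\iff\Phi_1(z)\in S\ \text{ and }\ z\oplus a\in Q_1\text{ for some }a\in\mathcal A .
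\]
Then the following hold.
\begin{enumerate}
\item $\mu(g)\ge\mu(S\circ\Phi_1)-N^{-3}$.
\item Let $k'\ge k$. If a pass with test $g$, string $x_{\le k'}$ and any schedule stalls at $i'$, then its stall set $Q_2$ is an anchor of width $r_1-100i'$ for $x_{\le k'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows from Lemma~\ref{l:shift}, because $N^{-14}/\theta=N^{-3}$.

For Item 2, first note that, given $x_{\le k}$ and a short string, we can evaluate $g$ on polynomially many points with one round of queries to $S$. This follows from (F1) and from (A2) for $Q_1$. Since $x_{\le k}$ is a prefix of $x_{\le k'}$, property (A2) for $Q_2$ follows as in Lemma~\ref{l:free}. Property (A1) holds by the choice of the hint $\kappa'$ that defines $Q_2$.

For (A3), let $u\in Q_2$ and $z=\iota_{i'}^{x_{\le k'}}(u)$. Since $g(z)=1$, there is $a\in\mathcal A$ with $z\oplus a\in Q_1$. Set
\[
  y=\Phi_1(z\oplus a).
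\]
By Lemma~\ref{l:free}, we have $y\in S$, and one round of queries recovers $x_{\le k}$ and $z\oplus a$ from $y$ and a short string. The index of $a$ takes $O(\log N)$ bits and gives us $z$, from which we read $u$. We now know $x_{\le k}$, so we can evaluate $g$. A second round therefore runs $\Rec^{g_{z,i'}}(\kappa')$, and a position in its list gives $x_{\le k'}$.
\end{proof}

\section{Comparability: Proof of Theorem~\ref{t:main}}\label{s:main}

\subsection{The Iterative Construction}

We proceed in stages $t=0,1,2,\dots$. At the start of stage $t$ we have an index $j\le n$ and a frame $\Phi$ over $x_{\le j}$, with domain $\Sigma^r$, such that:
\begin{enumerate}[label=(I\arabic*)]
\item $\Phi$ has $2t$ filling factors, and $r\le N/2^t$;
\item the busy positions of $\Phi$ are $1,\dots,q$, where $q\le r/100$;
\item $\mu(S\circ\Phi)\ge1/(2N)-9tN^{-2}$;
\item there is an anchor of width at least $r$ for $x_{\le j}$.
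\end{enumerate}
These hold for $t=0$, with $\Phi=\Phi_0$ and $j=q=0$. Each stage will either establish one of the two alternatives of the theorem, or restore the invariants for $t+1$. The construction ends once $r<10^6$. Thus $t\le\log N$ throughout, and (I3) gives $\mu(S\circ\Phi)\ge1/(4N)$.

There are two immediate ways to finish.
\begin{itemize}
\item If $r<10^6$, choose $u$ with $y=\Phi(u)\in S$. The plan and $u$ are short, so alternative (i) holds by (F1).
\item If we ever obtain an anchor for the whole of $x$, then alternative (ii) holds by (A1) and (A3).
\end{itemize}
So assume that $r\ge10^6$.

\paragraph{Filling free positions.}
Let $h=\lfloor0.009r\rfloor$. Take the schedule with $\tau_a=q+a$ whose blocks cover the last $100h$ positions, from right to left. It is a valid schedule and uses only free positions, because $q+h\le0.019r$ and $100h\le0.9r$.

For each $k\in\{j,\dots,n\}$, let $i(k)$ be the outcome of the pass with this schedule, test $S\circ\Phi$, and string $x_{\le k}$. Call $k$ \emph{early} if $100\,i(k)<r/2$. For an early $k$ the pass stalls, and Lemma~\ref{l:free} gives an anchor of width more than $r/2$ for $x_{\le k}$. In particular, we are done if $n$ is early.

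Otherwise, let $k$ be the least index in $\{j,\dots,n\}$ that is not early. Then
\begin{equation}\label{eq:anchor}
  \text{there is an anchor $Q^*$ of width at least $r/2$ for $x_{\le k}$.}
\end{equation}
Indeed, if $k=j$ this is (I4). If $k>j$, then $k-1$ is early, and we append the bit $x_k$.

Put $i=i(k)$, $r_1=r-100i$ and $\Phi_1=\Phi\circ\iota_i^{x_{\le k}}$. By \eqref{eq:loss},
\begin{equation}\label{eq:phi1}
  \mu(S\circ\Phi_1)\ge\mu(S\circ\Phi)-4N^{-2}\ge1/(5N).
\end{equation}

\paragraph{Case 1: the pass completes.}
Here $r_1=r-100h\le0.11r$. Let $b=r_1d$, and regard $f_1=S\circ\Phi_1$ as a test on $b$-bit strings. We apply the generator $E_b$ to the whole of $x$.

Suppose first that $\Prob_\sigma[f_1(E_b(x,\sigma))=1]\ge1/(10N)$. Choose such a seed $\sigma$. Then $y=\Phi_1(E_b(x,\sigma))$ lies in $S$, and it is computable from $x$, the plan and $\sigma$. This is alternative (i).

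Otherwise, by \eqref{eq:phi1}, the function $D(\sigma,v)=f_1(v)$ has $\adv_x(D)\ge1/(10N)$. By Lemma~\ref{l:rec}, there is a hint $\kappa$ with $x\in\Rec^D(\kappa)$ and
\[
  |\kappa|\le3b+2d\le(0.33r+2)\,d .
\]
Let $h^*=\lceil0.004r\rceil$, and pad $\kappa$ to a string $W\in\Sigma^{100h^*}$. We have $101h^*\le0.404r+101\le r/2$. Hence Lemma~\ref{l:store} applies to $W$ and the anchor $Q^*$ of \eqref{eq:anchor}, and it gives some $u\in Q^*$. Let $y\in S$ be the string that (A3) assigns to $u$. Given $y$ and short advice, the decoder works as follows.
\begin{enumerate}
\item It recovers $x_{\le k}$ and $u$ by (A3), using at most two rounds.
\item It recovers $W$, and hence $\kappa$, from $u$ by Lemma~\ref{l:store}. As $x_{\le k}$ is now known, the queries to $Q^*$ take one round by (A2).
\item It runs $\Rec^D(\kappa)$, which takes one round by (F1), and it selects $x$ from the list.
\end{enumerate}
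This is alternative (ii), with at most four rounds.

\paragraph{Case 2: the pass stalls.}
Since $k$ is not early, we have $0.1r\le r_1\le r/2$. Let $Q_1$ be the anchor for $x_{\le k}$ from Lemma~\ref{l:free}, and let $g$ be the test from Lemma~\ref{l:two}.

The busy positions of $\Phi_1$ are $1,\dots,q+i$, and $q+i\le0.019r$. We now fill them. Let
\[
  h'=\lceil(q+i)/100\rceil\le0.0002r .
\]
Take the schedule on $[r_1]$ whose blocks cover the first $100h'$ positions, and whose seed positions are the next $h'$ positions. It fits, because $101h'<0.1r$. Put $r_2=r_1-100h'$, so that $0.08r\le r_2\le r/2$.

For each $k'\in\{k+1,\dots,n\}$, consider the pass with this schedule, test $g$, and string $x_{\le k'}$. Whenever it stalls, Lemma~\ref{l:two} gives an anchor of width at least $r_2$ for $x_{\le k'}$. If none of these passes completes, we therefore have an anchor for $x$ and are done. (If $k=n$, that anchor is $Q_1$.)

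Otherwise, let $j'$ be the least $k'$ for which the pass completes, and set
\[
  \Phi_2=\Phi_1\circ\iota_{h'}^{x_{\le j'}} .
\]
This is a frame over $x_{\le j'}$ with domain $\Sigma^{r_2}$. We check the invariants for stage $t+1$.
\begin{enumerate}[label=(I\arabic*)]
\item We added two factors, and $r_2\le r/2$.
\item All busy positions of $\Phi_1$ have been filled. The busy positions of $\Phi_2$ are the $h'$ new seed positions, which now come first, and $h'\le0.0002r\le r_2/100$.
\item We have $g\le S\circ\Phi_1$ pointwise. By \eqref{eq:loss}, Item 1 of Lemma~\ref{l:two}, and \eqref{eq:phi1},
\[
  \mu(S\circ\Phi_2)\ \ge\ \mu\big(g\circ\iota_{h'}^{x_{\le j'}}\big)\ \ge\ \mu(g)-4N^{-2}\ \ge\ \mu(S\circ\Phi)-9N^{-2}.
\]
\item There is an anchor of width at least $r_2$ for $x_{\le j'-1}$. It is $Q_1$ if $j'=k+1$, and otherwise it comes from the stall for $k'=j'-1$. We append the bit $x_{j'}$.
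\end{enumerate}

The next stage uses the test $S\circ\Phi_2$, which costs one query to $S$ and involves neither $g$ nor $Q_1$. Moreover, the anchor in (I4) was built from the passes of the current stage, without using any earlier anchor. So only the plan grows from stage to stage, by $O(\log N)$ bits each time.

The construction thus ends in one of a constant number of ways, each with a fixed efficient algorithm and short advice. We let $\alpha$ specify which way occurred, together with that advice. This defines $\Gen$ and $\Dec$, and proves that $(y,\alpha)$ exists.

\subsection{Finding the Description}

We now carry out the construction given $x$ and access to $S$. It examines polynomially many tests, each of which can be evaluated efficiently. By sampling, we can estimate all their densities to any fixed inverse polynomial accuracy, with exponentially small probability of error. The choices are made as follows.
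\begin{itemize}
\item \emph{The string $\omega$.} A random $\omega$ gives density at least $3/(4N)$ with probability at least $1/(4N)$. We sample polynomially many, and keep the one with the largest estimated density.
\item \emph{Outcomes.} We estimate each $p_i$ within $\eta/2$, and take the first estimated drop of at least $3\eta$, or $h$ if there is none. This is an outcome as defined above.
\item \emph{Stall sets.} By Lemma~\ref{l:stall}, a random hint has $\mu(Q_\kappa)\ge N^{-10}/2$ with probability at least $N^{-10}/2$. We sample polynomially many hints, estimate the densities within $\theta$, and keep the best. Its density is at least $\theta$.
\item \emph{The remaining choices.} Elements of anchors and of $\Phi^{-1}(S)$ are found by sampling. In Case~1, a random seed $\sigma$ or a random hint $\kappa$ works with inverse polynomial probability, and we try both. Lemma~\ref{l:store} supplies its own algorithm. Each of these choices can be tested, so we repeat it polynomially many times. Shifts and list positions are found by enumeration.
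\end{itemize}
One attempt takes polynomial time and succeeds with probability at least $1/2$. We verify its output by querying whether $y\in S$ and by running $\Gen$ or $\Dec$, and we start again if the verification fails. This completes the proof of Theorem~\ref{t:main}.\qed

\section{Language Compression: Proof of Theorem~\ref{t:lc}}

We may assume that $n$ is large. Put $N=2n$ and $e=\lceil c\log^2N\rceil$, where $c$ is the constant of Theorem~\ref{t:main}, and let
\[
  m=\lceil\log|A^{=n}|\rceil+e+2\le N .
\]
Define
\[
  B=\big\{\Gen(1^N,x',\alpha')\ :\ x'\in A^{=n},\ |\alpha'|\le e\big\}\cap\bool^m,
  \qquad S=\bool^m\setminus B .
\]
Then $|B|\le2^{e+1}|A^{=n}|\le2^{m-1}$, so $S$ has density at least $1/2$. Membership in $B$ has a witness $(x',\alpha')$, which is checked by running $\Gen$ and making one query to $A$.

Let $x\in A^{=n}$. By the definition of $B$, alternative (i) of Theorem~\ref{t:main} is impossible. Hence $x=\Dec^S(1^N,y,\alpha)$ for some $y\in\bool^m$ and $|\alpha|\le e$. For $\nu\in\{1,2,3,4\}$, let $c_\nu$ be the number of distinct queries in round $\nu$ of this computation that belong to $B$.

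Our program stores $n$, $\alpha$, $c_1,\dots,c_4$ and $y$, and it simulates $\Dec$. In round $\nu$, it guesses $c_\nu$ distinct queries of that round, together with witnesses for their membership in $B$. It outputs $\bot$ if a witness fails. Otherwise it answers that these queries lie outside $S$ and that all the others lie in $S$.

Suppose that a path has not output $\bot$ and that its answers before round $\nu$ are correct. Then its queries in round $\nu$ are those of the true computation. Exactly $c_\nu$ of them are in $B$, so every successful guess gives correct answers, and some guess is successful. By induction, every path prints $x$ or $\bot$, and some path prints $x$. The program runs in time $\poly(n)$, and its length is
\[
  m+O(\log^2n)=\log|A^{=n}|+O(\log^2n).
\]
The oracle $A$ is used only to confirm membership. If $A\in\NP$, each query can therefore be replaced by a guessed witness.\qed

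\section{Finding Short Programs: Proof of Theorem~\ref{t:search}}

\paragraph{Item 1 implies Item 2.}
For $y\in\bool^m$, let $s=m-\lceil c\log^2m\rceil-2$. Let $P(y,1^t)$ accept if and only if the decision algorithm declares $(y,1^t,1^s)$ to be of high complexity. Then $P$ rejects whenever $\K^t(y)\le s$. There are fewer than $2^{m-1}$ programs of length at most $m-2$, so $P$ accepts at least half of all strings.

\paragraph{Item 2 implies Item 3.}
Let $P$ be a natural property with constant $a$, and let $(x,1^t)$ be the input. We may assume that $n$ is large. The algorithm builds a list of programs that print $x$ in time $\poly(t)$, and it outputs a shortest one. The list always includes the program of length $n+O(\log n)$ that contains $x$ literally. So it suffices to analyze the case $s=\K^t(x)<n$. If $t\ge2^n$, we can try all programs shorter than $n$ in time $\poly(t)$. Assume from now on that $t<2^n$.

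Put $N=2n$, and let $T$ be the least power of two above $t^C$, for a sufficiently large constant $C$. Note that $T$ is specified by $O(\log n)$ bits. For each $m$ with $\log n\le m\le N$, the set
\[
  S_m=\{y\in\bool^m\ :\ P(y,1^T)\text{ accepts}\}
\]
has density at least $1/N$, and it is decidable in time $\poly(t)$. We run the zero-error algorithm of Theorem~\ref{t:main} on $x$ and $S_m$. Whenever it returns a pair $(y,\alpha)$ satisfying (ii), we add to the list the program that runs $\Dec(1^N,y,\alpha)$ and answers its queries with $P(\cdot,1^T)$. This program has length $m+O(\log^2n)$, and it prints $x$ in time $\poly(t)$.

It remains to show that some small $m$ contributes a program. Let $c$ be the constant of Theorem~\ref{t:main}. For $|\alpha|\le c\log^2N$, we can print $\Gen(1^N,x,\alpha)$ by first running an optimal program for $x$. If $C$ is large enough, this gives
\[
  \K^T\big(\Gen(1^N,x,\alpha)\big)\le s+c'\log^2n
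\]
for an absolute constant $c'$. Take $m=s+\lceil c'\log^2n+a\log^2N\rceil$, which lies between $\log n$ and $N$. For this $m$, the property $P$ rejects every $m$-bit string of the form $\Gen(1^N,x,\alpha)$. So alternative (i) is impossible, and the pair returned satisfies (ii). The list therefore always contains a program of length $s+O(\log^2n)$.\qed

\end{document}
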